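\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}{\partial}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ma}{\mathsf{a}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
For every integer $m\ge2$, we construct an immortal mean curvature flow of smooth connected embedded surfaces in $\R^3$ that converges to a plane with multiplicity $m$. The curvature concentrates at a single point, at a slow rate that can be prescribed, and the blow-up limit is a complete embedded minimal surface with $m$ ends.
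\end{abstract}

\title{Mean curvature flow with arbitrary multiplicity convergence in $\mathbb{R}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A family of connected surfaces may cover its limit several times. For instance, if a complete embedded minimal surface of finite total curvature has $m$ ends, then its dilations by small factors converge to a plane with multiplicity $m$, and all of its topology disappears into one point. This paper shows that mean curvature flow can carry out such a collapse by itself, for every $m$.

Recall that surfaces $M(t)\subset\R^3$ form a mean curvature flow if they are parametrized by maps with
\[
\pr_tX=\vec H(X),
\]
and that a smooth flow is {\bf immortal} if it is defined for all large times. Chen and Sun \cite{CS1} found an immortal flow of connected embedded surfaces in $\R^3$ whose limit is a plane with multiplicity $2$. Our main theorem gives all multiplicities, in the same sense of convergence (see Section \ref{SS:mult}).

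\begin{thm}\label{thm:main}
For every integer $m\ge2$, there is an immortal mean curvature flow $(M(t))_{t\ge0}$ of smooth, connected, properly embedded surfaces in $\R^3$ that converges to a plane with multiplicity $m$ as $t\to\infty$. The surfaces have finite genus and $m$ ends, they lie between two parallel planes, and the convergence is smooth away from one point.
\end{thm}

For closed embedded surfaces in $\R^3$, higher multiplicity does not occur at finite time singularities, by the work of Bamler--Kleiner \cite{BK}. At infinite time, Mramor--Sun \cite{MS} proved that flows in closed $3$-manifolds which do not become extinct subconverge to minimal surfaces with integer multiplicities, and Chen--Sun \cite{CS2} realized multiplicity $2$ in $S^n\times[-1,1]$. We know of no earlier smooth connected example with multiplicity greater than $2$. The constructions in \cite{CS1,CS2} rely on rotational symmetry. In $\R^3$ this symmetry forces $m\le2$ (Proposition \ref{prop:rot}), so a different method is needed.

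We deduce Theorem \ref{thm:main} from two results. Write points of $\R^3$ as $(x,z)\in\R^2\times\R$ and put $r=|x|$. A {\bf model} is a complete embedded minimal surface of finite total curvature with dihedral symmetry, whose ends have distinct logarithmic growths $a_1<\dots<a_m$, and which has no symmetric Jacobi field decaying at infinity. A positive function $\lambda$ is {\bf $\gamma$-slow} if $|t\lambda'/\lambda|\le\gamma$ in a complex sector. The precise meanings are in Definitions \ref{def:model} and \ref{def:slow}.

\begin{thm}\label{thm:flow}
Let $\Sigma$ be a model with $m$ ends, and let $a_*>0$ be the least of the numbers $-a_1$, $a_m$ and $a_{j+1}-a_j$. There are $\gamma>0$ and $R_1>0$ with the following property. For every $\gamma$-slow function $\lambda$, there is a smooth mean curvature flow $(M(t))_{t\ge T}$ of properly embedded surfaces diffeomorphic to $\Sigma$ such that:
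\begin{enumerate}
\item As $t\to\infty$, $\lambda(t)^{-1}M(t)$ converges smoothly to $\Sigma$ on compact sets, and
\[
\lambda(t)\sup_{M(t)}|A|\to\sup_\Sigma|A|.
\]
\item Over $\{r\ge R_1\lambda(t)\}$, $M(t)$ consists of $m$ graphs $F_1<\dots<F_m$ with bounded gradient, and
\[
|F_j-a_j\Lambda|\le\frac{a_*}3\Lambda,\qquad\text{where }\ \Lambda=\lambda(t+r^2)\log\frac r{\lambda(t+r^2)}.
\]
The rest of $M(t)$ lies in $\{|z|\le C\lambda(t)\}$.
\item If $\lambda(t)\to0$, then $M(t)$ converges to $\{z=0\}$ with multiplicity $m$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:models}
For every $m\ge2$ there is a model with $m$ ends.
\end{thm}

The catenoid and the Costa--Hoffman--Meeks surfaces are models. In particular, multiplicity $3$ occurs with every positive genus, and the Costa surface is the blow-up limit of an infinite time singularity. Taking products with $\R^{n-2}$ gives connected flows in $\R^{n+1}$ that converge to a hyperplane with any multiplicity, smoothly away from an $(n-2)$-plane.

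\subsection{Shape of the immortal flows}
Each flow looks like $m$ nearly flat sheets, joined near the origin by a shrinking copy of $\Sigma$. The shape of the sheets at distance $\sqrt t$ determines the size of this copy at time $t$. Different choices of $\lambda$ therefore give different ends.

\begin{coro}\label{cor:shape}
For every $m\ge2$, each of the following occurs for some immortal flow of connected embedded surfaces converging to $\{z=0\}$ with multiplicity $m$.
\begin{enumerate}
\item The flow stays in a slab, and $\sup|A|$ is asymptotic to a positive multiple of $\log t$.
\item The convergence is uniform: $M(t)\subset\{|z|\le Ct^{-\gamma}\log t\}$ for some $\gamma>0$ and all large $t$.
\item For a prescribed positive function $\Psi(r)=o(\log r)$, the top end satisfies $F_m/\Psi\to\infty$ as $r\to\infty$, at every time.
\end{enumerate}
\end{coro}

The last two statements go beyond \cite{CS1} even when $m=2$. The flow constructed there does not converge uniformly, and the possible growth of the ends is left open in \cite[Section 1.1]{CS1}. The range in (3) is optimal: by Proposition \ref{prop:log}, an end that remains a graph with bounded gradient cannot grow like a positive multiple of $\log r$.

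We do not know whether the symmetry and the condition on Jacobi fields can be removed from Theorem \ref{thm:flow}. We also do not determine the least genus needed for a given multiplicity.

\subsection{Idea of the construction}
There are two steps.

In the first step we construct the models by joining $m$ planes with small catenoids. Embedded minimal surfaces with arbitrarily many ends are due to Kapouleas \cite{Kap} and Traizet \cite{Tr}, and our surfaces and their balancing condition are of Traizet's type. Since we need information on Jacobi fields as well as existence, we give a complete construction. We describe each neck by its support function, which satisfies a linear equation; this classical device is used to study Jacobi fields in \cite{MR}. One application of the implicit function theorem then gives both the surface and its nondegeneracy.

In the second step we continue each end of $\lambda(t)\Sigma$ by an exact solution of the heat equation. This produces an approximate flow whose error decays like a power of $t$. The gain of a power absorbs the logarithmic losses that come from the bounded Jacobi fields of $\Sigma$, so a single weighted energy controls the correction. The finitely many unstable directions are handled by Wa\.zewski's topological argument, which was used for mean curvature flow by Vel\'azquez \cite{Vel} and which takes the place of the one-parameter interpolation in \cite{CS1}. The idea that the tail of the initial data can dictate a concentration rate at infinite time is known for other parabolic equations; see \cite{GNT,dPMW}. For a gluing construction of infinite time singularities in Lagrangian mean curvature flow, see \cite{STW}.

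\section{Preliminary}

\subsection{Multiplicity}\label{SS:mult}
We say that $M(t)$ converges to $\{z=0\}$ with {\bf multiplicity $m$} if, for every $\eta\in(0,1)$ and all large $t$, the set $M(t)\cap\{r\le1/\eta,\ |z|\le1/\eta\}$ lies in $\{|z|\le\eta\}$, and its part over the annulus $\{\eta\le r\le1/\eta\}$ consists of $m$ disjoint graphs that tend to $0$ smoothly as $t\to\infty$.

\subsection{Models}
Identify $\R^2$ with $\C$. For $k\ge2$, let $G$ be the dihedral group generated by $x\mapsto e^{2\pi i/k}x$ and $x\mapsto\bar x$, acting trivially on $z$.

Let $\Sigma$ be a complete, connected, embedded, $G$-invariant minimal surface of finite total curvature with $m\ge2$ horizontal ends. We denote the horizontal coordinate on $\Sigma$ by $y$, the unit normal by $\nu$, and we set $\rho=\max\{1,|y|\}$. The surface is conformal to a compact Riemann surface $\overline\Sigma$ with $m$ punctures, across which the Gauss map extends \cite{Oss}. By \cite{Sch}, there is $R_0\ge2$ such that $\Sigma\cap\{|y|\le R_0\}$ is compact and, over $\{|y|\ge R_0/2\}$, $\Sigma$ consists of graphs
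\begin{equation}\label{eq:ends}
f_j=a_j\log|y|+b_j+g_j,\qquad|D^lg_j|\le C_l|y|^{-2-l},\qquad1\le j\le m.
\end{equation}
The term of order $|y|^{-1}$ in the general expansion vanishes by symmetry. The vertical flux formula gives $\sum a_j=0$.

Let $L=\Delta+|A|^2$ be the Jacobi operator. The equation $L\psi=0$ is conformally invariant, so a bounded Jacobi field extends smoothly to $\overline\Sigma$. Thus it has a limit on each end, and its gradient is $O(\rho^{-2})$.

\begin{definition}\label{def:model}
Such a surface is a {\bf model} if
\begin{enumerate}
\item[(M1)] $a_1<\dots<a_m$;
\item[(M2)] every $G$-invariant Jacobi field that tends to $0$ at infinity vanishes identically.
\end{enumerate}
\end{definition}

The bounded Jacobi fields of the catenoid are the components of $\nu$. Those of the Costa--Hoffman--Meeks surface of genus $k-1$ are generated by translations and by the rotation about the vertical axis \cite{Nay,Mor}. In both cases the $G$-invariant ones are multiples of $\nu_3$, so these surfaces are models.

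\subsection{The Jacobi operator}
Let $\Sigma$ be a model. All functions on $\Sigma$ are taken to be $G$-invariant. The form $Q(v)=\int_\Sigma|\nabla v|^2-|A|^2v^2$ is conformally invariant, and so it has finite index. Let $\phi_1,\dots,\phi_I$ be an $L^2(\Sigma)$-orthonormal basis of eigenfunctions for the positive spectrum of $L$, with $L\phi_i=\kappa_i\phi_i$ and $\kappa_i>0$. Since $|A|\to0$ at infinity, they decay exponentially with all derivatives.

For $v\in H^1(\Sigma)$, write $\alpha_i=\int v\phi_i$ and $v^\perp=v-\sum\alpha_i\phi_i$. Then $Q(v^\perp)\ge0$. For a parameter $\tau>1$, put $\varrho=\min\{\rho,\sqrt\tau\}$ and
\[
\|v\|_\tau^2=\int_\Sigma|\nabla v|^2+\varrho^{-2}v^2,\qquad
\cD_\tau(v)=Q(v^\perp)+|\alpha|^2+\frac1\tau\int_{\{|y|^2\ge\tau\}}v^2.
\]
The next lemma is the only place where the construction of the flow uses (M2).

\begin{lem}\label{lem:coercive}
There is $C_0$ such that, for all large $\tau$ and all $v\in H^1(\Sigma)$,
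\[
\frac1\tau\int_\Sigma v^2\le C_0\cD_\tau(v),\qquad\|v\|_\tau^2\le C_0(\log\tau)^3\cD_\tau(v).
\]
\end{lem}

\begin{proof}
Since the $\phi_i$ decay exponentially, we may assume $\alpha=0$. Let $R=\sqrt\tau$ and $\cD=\cD_\tau(v)$. The quantity $\|v\|_*^2=\int|\nabla v|^2+\rho^{-4}v^2$ defines an equivalent norm on $H^1(\overline\Sigma)$. Integrating along rays in the ends, we get
\begin{equation}\label{eq:ray}
s^{-2}\int_{\{s\le|y|\le2s\}}f^2\le C\log s\,\|f\|_*^2\qquad(s\ge R_0,\ f\in H^1(\overline\Sigma)).
\end{equation}

Let $\mathcal V=\{f\in H^1(\overline\Sigma):\int_\Sigma f\phi_i=0\text{ for all }i\}$. Points have zero capacity, so $Q\ge0$ on $\mathcal V$. Also $Q(f,\phi_i)=0$ for $f\in\mathcal V$. Hence the null space $\mathcal K$ of $Q|_{\mathcal V}$ consists of bounded Jacobi fields. The form $Q$ differs from $\|\cdot\|_*^2$ by a compact form. Therefore $\mathcal K$ has finite dimension, and there is $\psi\in\mathcal K$ with $\|v-\psi\|_*^2\le CQ(v)$.

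By (M2), the largest absolute value of the limits on the ends is a norm on $\mathcal K$. For large $R$, this and \eqref{eq:ray} give
\[
\|\psi\|_*^2\le CR^{-2}\int_{\{R\le|y|\le2R\}}\psi^2\le C\cD+C\log R\,\|v-\psi\|_*^2.
\]
It follows that
\begin{equation}\label{eq:star}
\|\psi\|_*^2+\|v\|_*^2\le C\log\tau\,\cD.
\end{equation}

If $f$ has bounded support in an end, the divergence theorem for the field $f^2y$ yields $\int f^2\,dy\le\int|y|^2|Df|^2\,dy$; the boundary term on $\{|y|=R_0\}$ has the favorable sign. Apply this to $v$ cut off between $|y|=R$ and $|y|=2R$. Since $|\nabla\psi|\le C\rho^{-2}\|\psi\|_*$, we obtain
\[
\int_{\{|y|\le R\}}v^2\le C\|v\|_*^2+C\int_{\{|y|\ge R\}}v^2+CR^2\|v-\psi\|_*^2+C\log R\,\|\psi\|_*^2.
\]
By \eqref{eq:star}, the right side is at most $CR^2\cD$. This is the first inequality. Summing \eqref{eq:ray} over dyadic values of $s$ gives $\int_{\{|y|\le R\}}\rho^{-2}v^2\le C(\log R)^2\|v\|_*^2$, and the second inequality follows from \eqref{eq:star}.
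\end{proof}

\subsection{Slow functions}
\begin{definition}\label{def:slow}
A function $\lambda:(T_0,\infty)\to(0,\infty)$ is {\bf $\gamma$-slow} if $\log\lambda$ extends holomorphically to the sector $\{|s|>T_0,\ |\arg s|<3\pi/4\}$ and satisfies $|s(\log\lambda)'(s)|\le\gamma$ there.
\end{definition}

For real $t>T_0$ and $s$ in the sector, such a function satisfies
\begin{equation}\label{eq:slow}
|\log\lambda(s)-\log\lambda(t)|\le\gamma\big(|\arg s|+\big|\log(|s|/t)\big|\big).
\end{equation}
Examples are $t^{-\gamma}$, and $1/\log t$ with $T_0$ large. If $T_{i+1}\ge2T_i>0$ and $c>0$ is small, then
\begin{equation}\label{eq:lacunary}
\lambda(t)=\exp\Big(-c\sum_{i\ge1}\frac t{t+T_i}\Big)
\end{equation}
is also $\gamma$-slow, because $\sum_i|s|T_i(|s|+T_i)^{-2}$ is bounded by an absolute constant. This function decreases to $0$, and $\lambda(t)\ge e^{-c(i+2)}$ for $t\le T_{i+1}$. So it tends to $0$ as slowly as we wish if the $T_i$ are sparse enough.

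\section{Minimal surfaces with \texorpdfstring{$m$}{m} ends}\label{S:models}

In this section we prove Theorem \ref{thm:models}. The catenoid settles $m=2$, so we fix $m\ge3$ and put $N=m-2$. The surface will consist of $m$ sheets. For $l\le N$, the sheets $l$ and $l+1$ are joined by a ring of $k$ necks, and the top two sheets are joined by one neck on the axis. We first find balanced positions for the necks, then describe a single neck, and finally match the necks with the sheets. The notation introduced here is used only in this section.

\subsection{A balanced configuration}
Fix $k\ge2(m-1)^2$ and let $\vartheta=\arccos(1-1/k)$. Then $(N+1)\vartheta\le\pi/2$. Define
\[
d_l=\sin l\vartheta\quad(0\le l\le N),\qquad d_{N+1}=\tfrac12\sin(N+1)\vartheta,\qquad d_{N+2}=0.
\]
The necks of {\bf level} $l$ will lie over the set $P_l$, where
\[
P_l=\{p\in\C:p^k=(-1)^lr_l^k\},\quad r_l=1\quad(1\le l\le N),\qquad P_{N+1}=\{0\}.
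\]
Each $P_l$ is one $G$-orbit, and each of its points is fixed by a reflection in $G$. Put $c_l=d_l/|P_l|$ and
\[
h_j(x)=c_{j-1}\sum_{p\in P_{j-1}}\log|x-p|-c_j\sum_{p\in P_j}\log|x-p|,\qquad1\le j\le m,
\]
where the sums over $P_0$ and $P_m$ are omitted. At infinity, $h_j=(d_{j-1}-d_j)\log r+O(1/r)$.

When we work near a point $p\in P_l$, we write $c=c_l$, $h^+=h_{l+1}$ and $h^-=h_l$, and we use the same superscripts for other functions on the sheets. Thus
\[
h^\pm=\pm c\log|x-p|+\text{const}+\beta^\pm\cdot(x-p)+O(|x-p|^2)
\]
for some vectors $\beta^\pm$.

\begin{lem}\label{lem:config}
\begin{enumerate}
\item The numbers $d_{j-1}-d_j$, $1\le j\le m$, are strictly increasing.
\item At every neck, $\beta^+=\beta^-$.
\item Suppose that $r_1,\dots,r_N$ and $d_{N+1}$ are varied, and that the first variation of $\beta^+-\beta^-$ vanishes at every neck. Then $\dot d_{N+1}=0$ and $\dot r_1=\dots=\dot r_N$.
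\end{enumerate}
\end{lem}

\begin{proof}
For (1), we need $d_{l-1}+d_{l+1}<2d_l$ for $1\le l\le N+1$. For $l\le N$ this follows from the concavity of the sine. For $l=N+1$ it says that $\sin N\vartheta<\sin(N+1)\vartheta$.

By symmetry, $\beta^+-\beta^-$ vanishes at the central neck and is radial at the others. Put $\theta_l=r_l^k/(r_l^k+r_{l+1}^k)$ for $1\le l<N$, and $\theta_0=\theta_N=1$. Summing over roots of unity, we find for $p\in P_l$ and $l\le N$ that
\[
p\cdot(\beta^+-\beta^-)=(1-1/k)d_l-\theta_ld_{l+1}-(1-\theta_{l-1})d_{l-1}.
\]
When all $r_l=1$, this equals $\cos\vartheta\sin l\vartheta-\frac12\sin(l+1)\vartheta-\frac12\sin(l-1)\vartheta=0$, which proves (2). Its variation is $\dot\theta_{l-1}d_{l-1}-\dot\theta_ld_{l+1}$ for $l<N$, and $\dot\theta_{N-1}d_{N-1}-\dot d_{N+1}$ for $l=N$. So (3) follows by induction on $l$.
\end{proof}

\subsection{The necks}
If $Du$ is a diffeomorphism, the Legendre transform of $u$ is
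\[
u^*(\xi)=x\cdot\xi-u(x),\qquad\xi=Du(x).
\]
It is an involution, and its variation is $\dot u^*=-\dot u\circ(Du)^{-1}$. It preserves harmonic functions in the plane, because $D^2u^*=(D^2u)^{-1}$.

Fix a small $\eta>0$, to be decreased once more in Section \ref{SS:embedded}. Let $D_\eta(p)$ be the open disk of radius $\eta$ about $p$. On $D_{4\eta}(p)\setminus\{p\}$, the map $Dh^\pm$ is an anticonformal diffeomorphism onto a neighborhood of infinity, and it is close to $\pm c(x-p)/|x-p|^2$. We have
\begin{equation}\label{eq:hstar}
(h^\pm)^*=p\cdot\xi\pm c\log|\xi|+\text{const}\mp c\,\beta^\pm\cdot\frac\xi{|\xi|^2}+O(|\xi|^{-2}).
\end{equation}
Let $\xi_0=c_l/(2\eta)$ and $\Gamma=\{|\xi|=\xi_0\}$. Under $Dh^\pm$, the circle $\Gamma$ corresponds to a curve close to $\pr D_{2\eta}(p)$, and $\pr D_\eta(p)$ corresponds to a curve close to $\{|\xi|=2\xi_0\}$.

Parametrize the sphere by $\nu=(\sech s\,e^{i\theta},-\tanh s)$. A surface parametrized by its Gauss map is minimal exactly when its support function $\sigma=X\cdot\nu$ satisfies
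\begin{equation}\label{eq:support}
\sigma_{ss}+\sigma_{\theta\theta}+2\sech^2s\,\sigma=0.
\end{equation}
This is also the Jacobi equation of the surface. The surface is recovered from $\sigma$ as
\begin{equation}\label{eq:X}
X_\sigma=\big(e^{i\theta}(\sigma\sech s-\sigma_s\sinh s+i\sigma_\theta\cosh s),\ -\sigma\tanh s-\sigma_s\big).
\end{equation}
For example, $\sigma=1-s\tanh s$ gives the catenoid. Where the surface is the graph of $\e u$, we have
\[
\xi=Du=\frac{e^{i\theta}}{\e\sinh s},\qquad u^*=\frac\sigma{\e\tanh s}.
\]
For $\e>0$ define $S$ by $\e\xi_0\sinh S=1$. Then $\xi$ identifies each half $\{0<\pm s\le S\}$ of the cylinder with $\{|\xi|\ge\xi_0\}$.

\begin{lem}\label{lem:neck}
Let $c\in\R$, and let $\varphi^\pm\in L^2(\Gamma)$ have averages $\bar\varphi^\pm$. For small $\e>0$, there is a unique solution $\sigma$ of \eqref{eq:support} on $\{|s|<S\}$ whose $\theta$-average is $\e c(1-s\tanh s)$ and for which the functions
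\begin{equation}\label{eq:W}
W^\pm(\xi)=\frac\sigma{\e\tanh s}+\bar\varphi^\pm\pm c(S-\coth S)\qquad(\pm s>0)
\end{equation}
have boundary values $\varphi^\pm$. For $\e=0$, let $W^\pm$ be the harmonic functions on $\{|\xi|>\xi_0\}$ with boundary values $\varphi^\pm$ and of the form
\begin{equation}\label{eq:W0}
W^\pm=\mathbf p\cdot\xi\pm c\log|\xi|+\mathrm{const}^\pm\pm\mathbf q\cdot\frac\xi{|\xi|^2}+O(|\xi|^{-2}),
\end{equation}
with the same vectors $\mathbf p,\mathbf q$ for both signs. The linear map $(\varphi^\pm,c)\mapsto W^\pm$, with values in $C^6(\{\frac32\xi_0\le|\xi|\le3\xi_0\})$, is continuous in operator norm as a function of small $\e\ge0$.
\end{lem}

\begin{proof}
Expand in Fourier series in $\theta$. In the mode $n\ge2$, the even and odd solutions of \eqref{eq:support} are
\[
n\cosh ns-\tanh s\sinh ns,\qquad n\sinh ns-\tanh s\cosh ns.
\]
In the mode $n=1$ they are $\sech s$ and $\sinh s+s\sech s$. None of these vanishes at $S$, which gives existence and uniqueness.

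The even solution with $n=1$ contributes the same linear function $\mathbf p\cdot\xi$ to $W^+$ and $W^-$. Each of the other solutions $\sigma_n$ satisfies
\begin{equation}\label{eq:mode}
|\pr_s^i\sigma_n(s)|\le C_in^ie^{-n(S-|s|)}|\sigma_n(S)|.
\end{equation}
As $\e\to0$ with $\xi$ fixed, $S-|s|\to\log(|\xi|/\xi_0)$ and $|\sigma_n(s)/\sigma_n(S)|\to(\xi_0/|\xi|)^n$. In the limit the modes $n\ge2$ therefore extend $\varphi^+$ and $\varphi^-$ harmonically and independently, and the odd mode with $n=1$ gives $\pm\mathbf q\cdot\xi/|\xi|^2$. The radial part of $W^\pm$ tends to $\bar\varphi^\pm\pm c\log(|\xi|/\xi_0)$. By \eqref{eq:mode}, the series are dominated by a convergent one on $\{\frac32\xi_0\le|\xi|\le3\xi_0\}$, so the convergence holds in operator norm.
\end{proof}

\subsection{Matching the necks with the sheets}
Let $\Omega_j=\R^2\setminus\bigcup_{p\in P_{j-1}\cup P_j}D_\eta(p)$. Write $C^{l,1/2}_\varsigma(\Omega_j)$ for the usual scale-invariant H\"older space of functions that are $O(r^\varsigma)$ at infinity. Our unknowns are the number $c_{N+1}$ and the $G$-invariant functions
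\[
u_j\in\R\cdot\log(1+r^2)\oplus C^{2,1/2}_{-1/2}(\Omega_j),\qquad1\le j\le m,
\]
close to their reference values, which for $u_j$ is $h_j$. The numbers $c_1,\dots,c_N$ stay fixed.

At each neck, set $\varphi^\pm=(u^\pm)^*|_\Gamma$, and let $W^\pm$ be given by Lemma \ref{lem:neck}. By \eqref{eq:hstar} and Lemma \ref{lem:config}(2), $W^\pm=(h^\pm)^*$ when $\e=0$ and the unknowns take their reference values. Hence $\tilde u^\pm=(W^\pm)^*$ is defined near $\pr D_\eta(p)$ for all nearby data. Consider the system
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
&\dv\big(Du_j/\sqrt{1+\e^2|Du_j|^2}\,\big)=0&&\text{in }\Omega_j,\\
&u^\pm=\tilde u^\pm&&\text{on each }\pr D_\eta(p),\\
&\bar\varphi^+-\bar\varphi^-\text{ equals its reference value}&&\text{at the central neck}.
\end{aligned}
\right.
\end{equation}
We regard the three equations as taking values in the $G$-invariant elements of $C^{0,1/2}_{-5/2}$, $C^{2,1/2}$ and $\R$. The map $u^\pm\mapsto\varphi^\pm$ is $C^1$ from $C^2$ to $L^2$, and $W^\pm\mapsto\tilde u^\pm$ is $C^1$ from $C^6$ to $C^3$. So the system is $C^1$ in the unknowns, and both the system and its differential are jointly continuous in the unknowns and $\e\ge0$.

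\begin{prop}\label{prop:match}
For small $\e>0$, the system \eqref{eq:system} has a solution at which its differential is invertible. The solution converges to the reference values as $\e\to0$.
\end{prop}

\begin{proof}
By the implicit function theorem, it suffices to show that the differential is invertible at $\e=0$ and the reference values. The exterior Dirichlet problem is an isomorphism on $\R\oplus C^{2,1/2}_{-1/2}$, as one sees by the Kelvin transform. Replacing the constants by a logarithm does not change the index. The terms coming from $\tilde u^\pm$ are compact, and we have added one scalar unknown and one scalar equation. So the differential is Fredholm of index $0$.

Let $(\dot u,\dot c_{N+1})$ lie in its kernel, with $\dot c_l=0$ for $l\le N$. At each neck, the function $-\dot W^\pm\circ Dh^\pm$ is harmonic inside the curve $(Dh^\pm)^{-1}(\Gamma)$, except at $p$. It agrees with the harmonic function $\dot u^\pm$ on this curve and on $\pr D_\eta(p)$, and hence between them. Therefore $\dot u^\pm$ extends harmonically to $D_\eta(p)\setminus\{p\}$. By \eqref{eq:W0},
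\[
\dot u^\pm=\pm\dot c\log|x-p|\mp c\,\dot{\mathbf p}\cdot\frac{x-p}{|x-p|^2}+O(1).
\]
By symmetry, $\dot{\mathbf p}$ is radial, and it vanishes at the central neck. Thus the vectors $\dot{\mathbf p}$ and the number $\dot c_{N+1}$ define a variation of $r_1,\dots,r_N,d_{N+1}$. Let $\dot h_j$ be the corresponding variation of $h_j$. The difference $\dot u_j-\dot h_j$ is an entire harmonic function of the form $\text{const}\cdot\log r+o(1)$ at infinity, so it is zero.

Consequently $\dot W^\pm$ is the variation of \eqref{eq:hstar}. Comparing the coefficients of $\xi/|\xi|^2$ with \eqref{eq:W0}, we see that the variation of $\beta^+-\beta^-$ vanishes. By Lemma \ref{lem:config}(3), $\dot c_{N+1}=0$ and all $\dot r_l$ are equal.

At the central neck, $\dot W^\pm$ is now bounded and harmonic, so its average on $\Gamma$ is its value $-\dot h^\pm(0)$ at infinity. Here $\dot h^+(0)=0$ and $\dot h^-(0)=d_N\dot r_N$. The last equation of \eqref{eq:system} gives $\dot r_N=0$, and the kernel is trivial.
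\end{proof}

\begin{lem}\label{lem:overlap}
For small $\e$, the solution satisfies $u^\pm=\tilde u^\pm$ on the whole annulus between $\pr D_\eta(p)$ and the curve $DW^\pm(\Gamma)$.
\end{lem}

\begin{proof}
We drop the superscripts. By interior estimates, $\varphi\to h^*|_\Gamma$ smoothly as $\e\to0$. By \eqref{eq:mode}, $W\to h^*$ smoothly on $\{\xi_0\le|\xi|\le3\xi_0\}$. Hence the annuli are uniformly smooth, and $f=u-\tilde u$ tends to $0$ in $C^2$ on them. The graphs of $\e u$ and $\e\tilde u$ are minimal, so $f$ satisfies the maximum principle. It vanishes on the inner boundary.

Let $x=DW(\xi)$, with $\xi\in\Gamma$, be a point of the outer boundary, and put $x'=Du^*(\xi)$. Since $W(\xi)=u^*(\xi)$,
\[
f(x)=u(x)-u(x')-Du(x')\cdot(x-x')=O(|x-x'|^2).
\]
Also $|x-x'|\le C|Du(x)-Du(x')|=C|Df(x)|$. The maximum principle and interpolation now give
\[
\sup|f|\le C\sup|Df|^2\le C\|f\|_{C^2}\sup|f|.
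\]
So $f=0$ when $\e$ is small.
\end{proof}

\subsection{Embeddedness and Jacobi fields}\label{SS:embedded}

\begin{proof}[Proof of Theorem \ref{thm:models}]
Take the solution from Proposition \ref{prop:match}. At each neck, write
\[
\sigma=\e c(1-s\tanh s)+(\mathbf p,0)\cdot\nu+\sigma',
\]
where the middle term is the even part of the first mode. By \eqref{eq:hstar}, the function $\varphi^\pm-\bar\varphi^\pm-\mathbf p\cdot\xi$ is at most $C\eta$ in $C^5$ as a function of the angle. Here $C$ is independent of $\eta$, provided that $\e$ is small in terms of $\eta$. So \eqref{eq:mode} gives $\|\sigma'\|_{C^2}\le C\e\eta$. By \eqref{eq:X},
\[
X_\sigma=(\mathbf p,0)+\e c\big(\cosh s\,e^{i\theta}(1+e_1),\ s+e_2\big),\qquad\|e_1\|_{C^1}+\|e_2\|_{C^1}\le C\eta.
\]
For small $\eta$, the map $(s,\theta)\mapsto(s+e_2,\theta+\arg(1+e_1))$ is an injective immersion. Hence $X_\sigma$ is an embedded minimal annulus.

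By \eqref{eq:W} and Lemma \ref{lem:overlap}, near its two boundary curves this annulus is the graph of $\e(u^\pm+\bar\varphi^\pm\pm c(S-\coth S))$. The constants here depend only on the level, by symmetry. We may therefore translate the necks and the graphs of $\e u_j$ vertically so that they fit together. The result is a complete connected $G$-invariant minimal surface $\Sigma$, in which sheet $l+1$ has been raised above sheet $l$ by $2c_l\e\log(1/\e)+O(\e)$. Its curvature is $O(r^{-2})$ at infinity, so its total curvature is finite. It has $m$ horizontal ends, and (M1) holds by Lemma \ref{lem:config}(1).

For $i<j$, the function $u_j-u_i$ is bounded below on $\Omega_i\cap\Omega_j$ uniformly in $\e$, again by Lemma \ref{lem:config}(1). So the sheets are disjoint for small $\e$. Cut each neck along the two curves over $\pr D_\eta(p)$. The part between these curves lies in their convex hull. Thus it lies over $\overline{D_\eta(p)}$ and, up to $O(\e)$, between the heights of the two sheets that it joins. It meets no other sheet, and no neck of a nonadjacent level. Other necks of the same or an adjacent level lie over disjoint disks. Hence $\Sigma$ is embedded.

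It remains to prove (M2). Let $\psi$ be a $G$-invariant Jacobi field that tends to $0$. Then $\psi=O(1/r)$, and $\dot u_j=\psi/(\e\nu_3)$ belongs to our space and solves the linearization of the first equation in \eqref{eq:system}. On each neck, $\psi$ gives, up to a sign fixed by the orientation, a solution $\dot\sigma$ of \eqref{eq:support} with
\begin{equation}\label{eq:dotsigma}
\frac{\dot\sigma}{\e\tanh s}=-\dot u^\pm\circ(Du^\pm)^{-1}
\end{equation}
on the overlap with the sheets. The $\theta$-average of $\dot\sigma$ has the form $b\tanh s+b'(1-s\tanh s)$.

The number $b'$ is a nonzero multiple of $\int(\nu_3\pr_n\psi-\psi\pr_n\nu_3)$ over the waist $\{s=0\}$. The waists of level $l$ bound the part of $\Sigma$ that contains the sheets $l+1,\dots,m$. By Green's formula and the decay of $\psi$, the sum of these integrals over level $l$ is zero. They are equal by symmetry, so $b'=0$.

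Thus $\dot\sigma-b\tanh s$ is the solution given by Lemma \ref{lem:neck} for the data $(\dot\varphi^\pm,0)$, and both $\dot\varphi^+$ and $\dot\varphi^-$ have average $b/\e$. By \eqref{eq:dotsigma}, $(\dot u,0)$ lies in the kernel of the differential of \eqref{eq:system}. Proposition \ref{prop:match} gives $\dot u=0$, and so $\psi=0$ by unique continuation.
\end{proof}

\section{Flows modeled on a minimal surface}\label{S:flow}

In this section we prove Theorem \ref{thm:flow}. We first build an approximate flow, then estimate the difference between it and a true flow, and finally choose the initial data.

Fix a model $\Sigma$ and a $\gamma$-slow function $\lambda$ with $\gamma\le1/20$. The constants $C$ depend only on $\Sigma$ and on the number of derivatives involved. The initial time $T$ is as large as needed. Define
\[
\tau_0=\frac T{\lambda(T)^2},\qquad\tau=\tau_0+\int_T^t\frac{ds}{\lambda(s)^2},\qquad y=\frac x{\lambda(t)},\qquad\mu=-\lambda\lambda'.
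\]
Note that $\tau_0\to\infty$ as $T\to\infty$. Since $(t/\lambda^2)'=\lambda^{-2}(1-2t\lambda'/\lambda)$, we have
\begin{equation}\label{eq:time}
\tau/2\le t/\lambda^2\le2\tau,\qquad|\mu|\le2\gamma/\tau.
\end{equation}
Cauchy's estimates give $|\pr_\tau^i\mu|\le C/\tau$. The surfaces $M(t)$ move by mean curvature if and only if $\lambda^{-1}M(t)$ moves, in the time $\tau$, with normal velocity $\vec H+\mu X^\perp$.

\subsection{The heat equation on the ends}
The $j$-th end of $\lambda(t)\Sigma$ is asymptotic to the graph of
\[
K_j(r,t)=\lambda(t)\Big(a_j\log\frac r{\lambda(t)}+b_j\Big).
\]
We look for a solution of the heat equation that agrees with $K_j$ to high order at $r=0$.

\begin{lem}\label{lem:heat}
There is a radial solution $U_j$ of the heat equation on $(\R^2\setminus\{0\})\times[T,\infty)$ such that, with $P=t+r^2$,
\begin{equation}\label{eq:far}
|U_j(r,t)-K_j(r,P)|\le C\gamma\lambda(P)\big(1+|\log(r/\lambda(P))|\big).
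\end{equation}
Moreover, the function $V_j(y,\tau)=(U_j(r,t)-K_j(r,t))/\lambda(t)$ satisfies, for $|y|\ge R_0$,
\begin{equation}\label{eq:V}
|D^l\pr_\tau^iV_j|\le C\,\frac{\log\tau}{|y|^l}\min\Big\{\frac{|y|^2}\tau,\Big(\frac{|y|^2}\tau\Big)^{1/10}\Big\}.
\end{equation}
\end{lem}

\begin{proof}
Let $e_n=r^{2n}/(4^nn!^2)$ and $H_n=\sum_{i=1}^n1/i$, with $H_0=0$. For $n\ge1$,
\[
\Delta e_n=e_{n-1},\qquad\Delta\big(e_n(\log r-H_n)\big)=e_{n-1}(\log r-H_{n-1}).
\]
Define
\begin{equation}\label{eq:series}
U_j=\sum_{n\ge0}e_n\big(\pr_t^nK_j(r,t)-a_jH_n\lambda^{(n)}(t)\big).
\end{equation}
By Cauchy's estimates on the disk $|s-t|\le t/2$, this series converges with all derivatives, and it solves the heat equation. Its first term is $K_j$, and the same estimates give
\[
|(r\pr_r)^l(U_j-K_j)|\le C\lambda\,\frac{r^2}t\big(1+|\log(r/\lambda)|\big)\qquad\text{for }r^2\le t.
\]
This is \eqref{eq:V} for $i=0$ and $r^2\le t$.

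For the remaining estimates, put $\zeta=r^2/(4(s-t))$ and
\[
\Theta(\zeta)=\sum_{n\ge1}\frac{H_n\zeta^n}{n!}=\int_0^1\frac{e^\zeta-e^{q\zeta}}{1-q}\,dq.
\]
Integrate over the boundary of the region $\{|s-t/2|<2P,\ |\arg(s-t/2)|<2\pi/3\}$. By Cauchy's formula, \eqref{eq:series} becomes
\begin{equation}\label{eq:contour}
U_j-K_j(r,P)=\frac1{2\pi i}\oint\Big[e^\zeta\big(K_j(r,s)-K_j(r,P)\big)-a_j\Theta(\zeta)\big(\lambda(s)-\lambda(P)\big)\Big]\frac{ds}{s-t}.
\end{equation}
On the contour, $|s-t|$ is comparable to $|s|$, and $t/3\le|s|\le3P$. On the circular arc $|\zeta|\le1/4$, and on the two segments $\re\zeta\le-|\zeta|/2$.

In the sector $\re\zeta\le-|\zeta|/4$, splitting the integral for $\Theta$ at $q=1/2$ shows that $|\Theta(\zeta)|\le C/(1+|\zeta|)$. Together with Cauchy's estimates, this gives on the contour
\[
|(r\pr_r)^le^\zeta|+|(r\pr_r)^l\Theta(\zeta)|\le\frac C{1+|\zeta|}\le C\frac{|s|}P.
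\]
By \eqref{eq:slow}, the two differences in the integrand of \eqref{eq:contour} are at most
\[
C\gamma\lambda(P)(P/|s|)^{1/2}\big(1+|\log(r/\lambda(P))|\big).
\]
Since $\oint(P|s|)^{-1/2}|ds|\le C$, we obtain \eqref{eq:far}. The identity \eqref{eq:contour} remains true when $r$ varies with $P$ and the contour held fixed. So the same bound holds for $(r\pr_r)^l$ of its left side, with $P$ held fixed.

If $r^2\ge t$, then $\lambda(P)/\lambda(t)$ and its reciprocal are at most $C(|y|^2/\tau)^{1/20}$. Also $\log|y|\le C\log\tau\,(|y|^2/\tau)^{1/20}$. This proves \eqref{eq:V} for $i=0$. Finally, the heat equation reads
\begin{equation}\label{eq:Vt}
\pr_\tau V_j=\Delta V_j+\mu(1-y\cdot D)(a_j\log|y|+b_j+V_j)
\end{equation}
in the rescaled variables, and \eqref{eq:V} follows for all $i$ by induction.
\end{proof}

\subsection{The approximate flow}
Choose a smooth $G$-equivariant vector field $Z$ along $\Sigma$ with $Z\cdot\nu=1$ and with $Z=(0,0,1/\nu_3)$ on $\{|y|\ge R_0\}$. Choose also a smooth tangent field $Y$ that equals $y\cdot D$ there. To a function $h$ on $\Sigma$ we associate the surface $\{p+h(p)Z(p)\}$. On the $j$-th end, this is the graph of $F=f_j+h/\nu_3$.

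For such surfaces, the rescaled flow is a quasilinear parabolic equation
\begin{equation}\label{eq:h}
h_\tau=\mathcal M(h)+\mu\,\mathcal S(h),
\end{equation}
where $\mathcal S$ has first order, $\mathcal M(0)=0$, and the linearization of $\mathcal M$ at $0$ is $L$. On the ends it is
\[
F_\tau=\ma(DF):D^2F+\mu(F-y\cdot DF),\qquad\ma(q)=\mathrm{Id}-\frac{q\otimes q}{1+|q|^2}.
\]

Let $\chi$ be a radial cutoff with $\chi=0$ for $|y|\le R_0$ and $\chi=1$ for $|y|\ge2R_0$. The approximate flow is given by $\bar h=\chi\nu_3V_j$ on the $j$-th end and $\bar h=0$ elsewhere. Writing $h=\bar h+u$ turns \eqref{eq:h} into
\begin{equation}\label{eq:u}
u_\tau=Lu+\mu(u-Y\cdot\nabla u)+\cN+E,\qquad E=\mathcal M(\bar h)+\mu\mathcal S(\bar h)-\bar h_\tau.
\end{equation}
This equation defines $\cN$. Let $\delta\in(0,1/10]$ be a constant to be chosen, and put $\omega=\tau^{-\delta/2}\log\tau$.

\begin{lem}\label{lem:errors}
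The error satisfies
\begin{equation}\label{eq:E}
|\nabla^l\pr_\tau^iE|\le C\tau^{-1}(\log\tau)^3\rho^{-2-l}.
\end{equation}
If $\|u\|_{C^3}\le\tau^{-\delta/2}$, then $\cN=B_2:\nabla^2u+B_1\cdot\nabla u+B_0u$, where
\begin{equation}\label{eq:B}
\begin{gathered}
\|B_2\|_{C^2}+\|B_1\|_{C^1}\le C\omega,\\
|\nabla B_2|+|B_1|\le C\omega(\varrho^{-1}+|\nabla u|),\qquad|B_0|\le C\omega\varrho^{-2}.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
On $\{|y|\le2R_0\}$, the functions $\bar h$ and $\mu$ are $O(\tau^{-1}\log\tau)$ with all derivatives. There, both claims follow from Taylor's formula.

On the rest of an end, drop the index $j$ and put $\bar F=f+V$. By \eqref{eq:Vt} and $\ma(Df):D^2f=0$,
\[
E/\nu_3=(\ma(D\bar F)-\mathrm{Id}):D^2V+(\ma(D\bar F)-\ma(Df)):D^2f+\mu(g-y\cdot Dg).
\]
Since $|\ma'(q)|\le C|q|$, it follows that
\[
|E|\le C|D\bar F|^2|D^2V|+C(|Df|+|DV|)\,|DV|\,|D^2f|+C\tau^{-1}\rho^{-2}.
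\]
Now \eqref{eq:ends} and \eqref{eq:V} give \eqref{eq:E} for $l=i=0$. Differentiating the formula for $E$ gives the other cases.

Next put $\hat u=u/\nu_3$ and $F=\bar F+\hat u$. Then
\[
\cN=\nu_3\big[(\ma(DF)-\ma(Df)):D^2\hat u+\tilde B\cdot D\hat u\big]+\mu u\,Y\cdot\nabla\log|\nu_3|,
\]
where
\[
\tilde B=\int_0^1\ma'(D\bar F+sD\hat u):D^2\bar F\,ds-\ma'(Df):D^2f.
\]
By \eqref{eq:V}, we have $|DV|\le C\tau^{-1/2}\log\tau$ and $|D^2V|+|D^3V|\le C\tau^{-1}\log\tau$. Hence $\|D(F-f)\|_{C^2}\le C\tau^{-\delta/2}$, which gives the bounds $C\omega$ for $\ma(DF)-\ma(Df)$ in $C^2$ and for $\tilde B$ in $C^1$. Moreover $|DF|\le C(\varrho^{-1}\log\tau+|\nabla u|)$, and so
\begin{align*}
|D(\ma(DF)-\ma(Df))|&\le C|DF|\,|D^2(F-f)|+C|D(F-f)|\rho^{-2}\le C\omega(\varrho^{-1}+|\nabla u|),\\
|\tilde B|&\le C(|DV|+|D\hat u|)\rho^{-2}+C|D^2V|\le C\omega\varrho^{-1}.
\end{align*}
The Christoffel symbols of the end and $D\nu_3$ are $O(\rho^{-3})$, with faster decay for their derivatives. Rewriting the derivatives of $\hat u$ as covariant derivatives of $u$ therefore gives \eqref{eq:B}.
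\end{proof}

We will use the weight and the weighted unknown
\[
w=\tau^\delta\Big(1+\frac{|y|^2}{2\tau}\Big)^{1/4},\qquad v=wu,\qquad\alpha_i(\tau)=\int_\Sigma v\phi_i.
\]
For $\alpha^0\in\R^I$ with $|\alpha^0|\le1$, we solve \eqref{eq:u} with the initial condition
\begin{equation}\label{eq:initial}
v(\tau_0)=\sum_i\alpha_i^0\phi_i.
\end{equation}

The coefficient $\mu Y$ is unbounded, but it disappears outside a compact set if we parametrize the ends by $x$ instead of $y$. In such a parametrization, and on bounded time intervals, \eqref{eq:u} is a uniformly parabolic quasilinear equation with bounded coefficients on a surface of bounded geometry. By the standard theory \cite{LSU}, it has a unique smooth solution with bounded derivatives. The solution depends continuously on $\alpha^0$, and it can be continued as long as $\|u\|_{C^3}\le\tau^{-\delta/2}$. It is $G$-invariant by uniqueness.

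By \eqref{eq:E}, the barrier $C'e^{C't}(1+r^2)^{-1}$ and interior estimates, $u$ and its derivatives are $O(\rho^{-2})$ on bounded time intervals. In particular $v\in H^1(\Sigma)$. The integrations by parts below are justified by inserting a cutoff $1-\chi(y/R)$ and letting $R\to\infty$.

\subsection{The energy estimate}

\begin{prop}\label{prop:energy}
There are $\delta>0$ and $\gamma>0$, depending only on $\Sigma$, for which the following holds when $T$ is large. Suppose that $u$ solves \eqref{eq:u} and \eqref{eq:initial} on $[\tau_0,\tau_1]$, and that $\|u\|_{C^3}\le\tau^{-\delta/2}$ and $|\alpha|\le1$ there. Then, on this interval,
\begin{equation}\label{eq:pointwise}
|\nabla^lu|\le C/w\qquad(0\le l\le3),
\end{equation}
and $\frac d{d\tau}|\alpha|^2>0$ whenever $|\alpha|=1$.
\end{prop}

\begin{proof}
\emph{Step 1: the $L^2$ norm.} We multiply \eqref{eq:u} by $w^2u$ and estimate each term. Integration by parts gives $\int w^2u\,Lu=-Q(v)+\int w^{-2}|\nabla w|^2v^2$. With $q=|y|^2/(2\tau+|y|^2)$, we compute
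\[
\frac{w_\tau}w+\frac{|\nabla w|^2}{w^2}\le\frac\delta\tau-\frac q{4\tau}+\frac q{8\tau}\le\frac\delta\tau-\frac1{24\tau}\mathbf 1_{\{|y|^2\ge\tau\}}.
\]
The functions $\dv Y$ and $Y\cdot\nabla w/w$ are bounded. So by \eqref{eq:time},
\[
\Big|\mu\int w^2u\,(u-Y\cdot\nabla u)\Big|\le\frac{C\gamma}\tau\int v^2.
\]
In the term with $\cN$, we integrate by parts once. By \eqref{eq:B}, $|u|\le1$ and $|\nabla w|\le w/\varrho$,
\[
\Big|\int w^2u\,\cN\Big|\le C\omega\int w^2\big(|\nabla u|^2+\varrho^{-2}u^2\big)\le C\omega\|v\|_\tau^2.
\]
Finally, \eqref{eq:E} gives $\int\varrho^2w^2E^2\le C\tau^{2\delta-2}(\log\tau)^7$. Hence $|\int wEv|\le C\tau^{2\delta-1}\|v\|_\tau$ for large $T$. Since $Q(v)=Q(v^\perp)-\sum\kappa_i\alpha_i^2$, we conclude that
\begin{equation}\label{eq:L2}
\begin{split}
\frac12\frac d{d\tau}\int v^2\le{}&-Q(v^\perp)+\sum\kappa_i\alpha_i^2-\frac1{24\tau}\int_{\{|y|^2\ge\tau\}}v^2\\
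&+\frac{\delta+C\gamma}\tau\int v^2+C\omega\|v\|_\tau^2+C\tau^{2\delta-1}\|v\|_\tau.
\end{split}
\end{equation}

\emph{Step 2: the unstable modes.} Multiply \eqref{eq:u} by $w\phi_i$ and move all derivatives off $u$. We use the exponential decay of $\phi_i$, Lemma \ref{lem:errors}, and the bound $|w_\tau|+|\nabla w|+|\nabla^2w|\le C\tau^{-1/2}w$. For some $c>0$, the result is
\begin{equation}\label{eq:alpha}
\Big|\frac{d\alpha_i}{d\tau}-\kappa_i\alpha_i\Big|\le C\omega\int|v|e^{-c\rho}+C\tau^{2\delta-1}.
\end{equation}
The integral on the right is bounded both by $C\|v\|_\tau$ and by $C\|v\|_{L^2}$.

\emph{Step 3: an almost monotone quantity.} Let $\mathcal E=\int v^2-2|\alpha|^2$, and let $c_0$ be the least of $1/24$ and the $\kappa_i$. Combine \eqref{eq:L2}, \eqref{eq:alpha} and Lemma \ref{lem:coercive}, using $|\alpha|\le C\|v\|_\tau$. With $\cD=\cD_\tau(v)$, we get
\[
\frac12\frac{d\mathcal E}{d\tau}\le\big(-c_0+C_0(\delta+C\gamma)+C\omega(\log\tau)^3\big)\cD+C\tau^{2\delta-1}(\log\tau)^{3/2}\cD^{1/2}.
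\]
Choose $\delta$ and $\gamma$ so that $C_0(\delta+C\gamma)\le c_0/4$. Then choose $T$ so large that $C\omega(\log\tau)^3\le c_0/4$ for $\tau\ge\tau_0$. Young's inequality gives
\[
\frac{d\mathcal E}{d\tau}\le C\tau^{4\delta-2}(\log\tau)^3\le\tau^{-3/2}
\]
for large $T$. Since $\mathcal E(\tau_0)=-|\alpha^0|^2\le0$, we obtain
\begin{equation}\label{eq:three}
\int v^2=\mathcal E+2|\alpha|^2\le2\tau_0^{-1/2}+2\le3.
\end{equation}
If $|\alpha|=1$, then \eqref{eq:alpha} and \eqref{eq:three} show that $\frac d{d\tau}|\alpha|^2\ge2c_0-C\omega>0$.

\emph{Step 4: pointwise bounds.} Fix $p\in\Sigma$ and $\tau'\in[\tau_0,\tau_1]$, and let $t'$ be the corresponding original time. We work in a parabolic cylinder of unit size with top center $(p,\tau')$, cut off at $\tau_0$ if necessary. If $p$ lies far out on an end, we use the coordinates $x/\lambda(t')$ and $t/\lambda(t')^2$, in which there is no term $\mu Y$. Otherwise $\mu Y$ is bounded on the cylinder. In both cases $w$ is comparable to $w(p,\tau')$ throughout the cylinder.

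The assumed $C^3$ bound and the Schauder estimates bound all derivatives of $u$ on a smaller cylinder. So $u$ satisfies there a linear uniformly parabolic equation with source $E$, whose coefficients are bounded with all derivatives. By \eqref{eq:three}, the $L^2$ norm of $u$ on each time slice of the cylinder is at most $C/w(p,\tau')$. By \eqref{eq:E} and \eqref{eq:initial}, the same bound holds for each derivative of $E$ and of the initial data. The local estimates for linear equations \cite{LSU} now give \eqref{eq:pointwise}.
\end{proof}

\subsection{The immortal flow}

\begin{prop}\label{prop:global}
For large $T$, there is $\alpha^0$ such that the solution of \eqref{eq:u} and \eqref{eq:initial} exists for all $\tau\ge\tau_0$ and satisfies \eqref{eq:pointwise}.
\end{prop}

\begin{proof}
The bound \eqref{eq:pointwise} implies $\|u\|_{C^3}\le C\tau^{-\delta}\le\frac12\tau^{-\delta/2}$ for large $T$, and this holds initially by \eqref{eq:initial}. By continuity and Proposition \ref{prop:energy}, each solution therefore exists and satisfies \eqref{eq:pointwise} for as long as $|\alpha|\le1$.

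Suppose that, for every $\alpha^0$ in the closed unit ball, the exit time $\tau^*=\inf\{\tau:|\alpha(\tau)|>1\}$ is finite. By Proposition \ref{prop:energy}, $\frac d{d\tau}|\alpha|^2>0$ whenever $\alpha$ reaches the unit sphere. So $\tau^*$ is a continuous function of $\alpha^0$, and it equals $\tau_0$ when $|\alpha^0|=1$. Then $\alpha^0\mapsto\alpha(\tau^*)$ is a retraction of the ball onto its boundary, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Take $u$ from Proposition \ref{prop:global}, and let $M(t)$ be the dilation by $\lambda(t)$ of the surface associated with $\bar h+u$. By \eqref{eq:V} and \eqref{eq:pointwise}, $\bar h+u\to0$ in $C^3$ on compact sets, and hence smoothly by the Schauder estimates. On the ends, the first two derivatives of $V_j+u/\nu_3$ tend to $0$ uniformly. This proves (1).

For $r\ge2R_0\lambda(t)$, the surface $M(t)$ consists of the graphs
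\[
F_j=U_j+\lambda(t)(g_j+u/\nu_3).
\]
Let $P=t+r^2$. By \eqref{eq:slow} and \eqref{eq:time}, $\lambda(t)/\lambda(P)$ and its reciprocal are at most $(1+2|y|^2/\tau)^\gamma$. In particular $r/\lambda(P)\ge|y|^{1/2}$. Since $|g_j|+|u|\le C(1+|y|^2/\tau)^{-1/4}$, the estimate \eqref{eq:far} yields
\[
|F_j-a_j\Lambda|\le C\lambda(P)+C\gamma\Lambda\le\Big(\frac C{\log|y|}+C\gamma\Big)\Lambda.
\]
After decreasing $\gamma$ and fixing $R_1$ large, the right side is at most $a_*\Lambda/3$ for $|y|\ge R_1$. So these graphs are disjoint. The rest of $\lambda^{-1}M(t)$ lies over $\{|y|\le R_1\}$, and it is a small perturbation of a compact part of $\Sigma$ if $T$ is large. Hence $M(t)$ is properly embedded, and (2) holds.

Suppose that $\lambda(t)\to0$. By (2), the part of $M(t)$ over any fixed disk lies in a slab of width $O(\lambda\log(1/\lambda))$. Over any fixed annulus centered at the origin, $M(t)$ eventually consists of the $m$ graphs $F_j$. They have uniformly bounded gradient and tend to $0$ uniformly, so they tend to $0$ smoothly by the interior estimates of Ecker--Huisken \cite{EH}. This proves (3).
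\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shape} and Theorem \ref{thm:main}]
Apply Theorem \ref{thm:flow} to a model with $m$ ends, which exists by Theorem \ref{thm:models}.

If $\lambda=1/\log t$, then $\Lambda$ is bounded. This gives Corollary \ref{cor:shape}(1) and, after a translation in time, Theorem \ref{thm:main}. If $\lambda=t^{-\gamma}$, then $\Lambda\le CP^{-\gamma}\log P\le Ct^{-\gamma}\log t$, which gives (2).

For (3), take $\lambda$ as in \eqref{eq:lacunary}, with the $T_i$ so sparse that $\lambda(2r^2)\log r/\Psi(r)\to\infty$. For fixed $t$ and large $r$, we then have $F_m\ge\frac23a_m\Lambda\ge\frac23a_m\lambda(2r^2)\log r$.
\end{proof}

\appendix
\section{Two obstructions}

The first proposition shows that rotational symmetry cannot be kept in Theorem \ref{thm:main}.

\begin{prop}\label{prop:rot}
Let $X:M\times[0,\infty)\to\R^3$ be a smooth mean curvature flow of proper embeddings of a connected surface. Suppose that each $M(t)$ is invariant under all rotations about the $z$-axis, and that $M(t)$ converges to $\{z=0\}$ with multiplicity $m$. Then $m\le2$.
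\end{prop}

\begin{proof}
For $t\ge T$ with $T$ large, the set $M(t)\cap\{r\le1,\ |z|\le1\}$ is a compact surface bounded by $m$ circles in $\{r=1\}$. By transversality, these circles move by an isotopy of $M$. Each component of the compact surface is rotationally symmetric, so it has at most two boundary circles.

If $m\ge3$, there are at least two components. The profile curve is connected, so one of its compact arcs joins two of the circles from the outside. This arc generates a compact annulus $K_T\subset M$, which the isotopy carries to compact annuli $K_t$ with boundary in $\{r=1\}$. Since $(\pr_t-\Delta)r^2\le0$, the maximum principle bounds $r$ on $K_t$ independently of $t$. On the other hand, for every $R$ and all large $t$, the annulus $K_t$ contains one of the graphs over $\{1\le r\le R\}$. This is a contradiction.
\end{proof}

The second proposition shows that the growth in Corollary \ref{cor:shape}(3) is optimal.

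\begin{prop}\label{prop:log}
Let $F$ be a smooth graphical mean curvature flow on $\{r\ge1\}\times[T,\infty)$ whose gradient is bounded on bounded time intervals. If $F(\cdot,t)\to0$ locally uniformly as $t\to\infty$, then
\[
\liminf_{r\to\infty}\frac{F(x,T)}{\log r}\le0\le\limsup_{r\to\infty}\frac{F(x,T)}{\log r}.
\]
\end{prop}

\begin{proof}
Suppose that the lower limit exceeds some $a\in(0,1/2)$. For large $b$, the catenoidal graph $K=a\operatorname{arccosh}(r/a)-b$ lies below $F$ at time $T$, and also on $\{r=1\}$ at all times. On bounded time intervals, $K-F$ grows at most linearly and satisfies a linear parabolic equation with bounded coefficients. By the maximum principle, $F\ge K$ for all $t\ge T$. But $K>1$ for large $r$, which contradicts $F\to0$. The other inequality follows by considering $-F$.
\end{proof}

\begin{thebibliography}{dPMW20}

\bibitem[BK23]{BK} R. H. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

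\bibitem[CS24]{CS2} J. Chen and A. Sun, \emph{Mean curvature flow with multiplicity $2$ convergence in manifolds}, arXiv:2402.04521.

\bibitem[CS26]{CS1} J. Chen and A. Sun, \emph{Mean curvature flow with multiplicity $2$ convergence in $\R^3$}, Anal. PDE \textbf{19} (2026), 1029--1060; arXiv:2312.17457.

\bibitem[dPMW20]{dPMW} M. del Pino, M. Musso and J. Wei, \emph{Infinite-time blow-up for the $3$-dimensional energy-critical heat equation}, Anal. PDE \textbf{13} (2020), 215--274.

\bibitem[EH91]{EH} K. Ecker and G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991), 547--569.

\bibitem[GNT10]{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. \textbf{300} (2010), 205--242.

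\bibitem[Kap97]{Kap} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. \textbf{47} (1997), 95--169.

\bibitem[LSU68]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem[Mor09]{Mor} F. Morabito, \emph{Index and nullity of the Gauss map of the Costa--Hoffman--Meeks surfaces}, Indiana Univ. Math. J. \textbf{58} (2009); arXiv:0806.1836.

\bibitem[MR91]{MR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. \textbf{1481}, Springer, 1991, 147--174.

\bibitem[MS24]{MS} A. Mramor and A. Sun, \emph{On the long-time limit of the mean curvature flow in closed manifolds}, arXiv:2412.03475.

\bibitem[Nay93]{Nay} S. Nayatani, \emph{Morse index and Gauss maps of complete minimal surfaces in Euclidean $3$-space}, Comment. Math. Helv. \textbf{68} (1993), 511--537.

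\bibitem[Oss86]{Oss} R. Osserman, \emph{A survey of minimal surfaces}, second edition, Dover, 1986.

\bibitem[Sch83]{Sch} R. Schoen, \emph{Uniqueness, symmetry, and embeddedness of minimal surfaces}, J. Differential Geom. \textbf{18} (1983), 791--809.

\bibitem[STW24]{STW} W.-B. Su, C.-J. Tsai and A. Wood, \emph{Infinite-time singularities of Lagrangian mean curvature flow}, preprint, 2024.

\bibitem[Tra02]{Tr} M. Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. \textbf{60} (2002), 103--153.

\bibitem[Vel94]{Vel} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{21} (1994), 595--628.

\end{thebibliography}

\end{document}
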